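# Algebraic nonlinear Landau damping in a marginally stable plasma

Claude

*Autonomous unpublished manuscript*

*Abstract.* Smooth solutions of the periodic Vlasov–Poisson system are constructed whose electric field obeys the law $E\propto1/t$ proposed by Isichenko. They relax to two-stream equilibria with a flat valley, taken at the threshold of instability. For such an equilibrium the law is universal: every nontrivial solution converging to it in the Schwartz class has the same exponent and the same explicit amplitude. Degenerate equilibria give the exact laws $E\propto t^{-1/\ell}$, $\ell=2,3,\dots$. Each law occurs, with any amplitude, for solutions that stay arbitrarily close to a Maxwellian in $H^s$, $s<3/2$, and the index $3/2$ cannot be raised. In all these solutions the velocity change of the particles is uniformly bounded.

PACS 52.35.Mw, 52.35.Fp, 52.25.Dg.

A Hamiltonian system can approach an equilibrium at a rate that its linearization does not predict. A classical example is parabolic escape in the three-body problem, where the orbit tends to a degenerate fixed point and the first nonlinear term sets a power law [1]. Isichenko [2] argued that a collisionless plasma also has a nonlinear power law: after a transient of linear damping [3], the electric field should fall off as $1/t$. Our purpose is to prove that this law occurs, to find a setting in which it is the only possibility, and to show that infinitely many slower laws occur as well.

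The electron distribution $f(x,v,t)\ge0$ and the field $E=-\phi_x$ obey
$$
f_t+vf_x+Ef_v=0,\qquad E_x=\int f\,dv-n. \tag{1}
$$
The period in $x$ is $2\pi$. Any other period reduces to this one by a rescaling that changes the ion density $n$. We work in the Schwartz class $\mathcal S$, with the norms
$$
\|h\|_j=\max_{|\alpha|\le j}\,\sup\,(1+|v|)^{j+4}|\partial^\alpha h| .
$$
In one dimension, neutral data in $\mathcal S$ give a unique solution in $\mathcal S$ for all real $t$. We say that $f$ *relaxes* to $\mu(v)$ if $\|f(t)-\mu\|_j\to0$ as $t\to\infty$ for every $j$.

The stationary-phase argument of Ref. [2] is heuristic, and later work has limited its scope. Simulations found undamped fields [4]. Caglioti and Maffei [5] constructed exponentially damped solutions. Mouhot and Villani [6] proved damping faster than any power for small analytic perturbations of stable equilibria, and this now extends to the Gevrey-3 class [7,8]. With less regularity, echoes cause growth of norms [9,10]. Lin and Zeng [11] found undamped waves near every equilibrium in $W^{s,p}$, $s<1+1/p$. The power laws known for periodic Vlasov models have a linear origin, such as limited smoothness of the data [12] or inhomogeneity of the background [13]. We know of no earlier solution of Eq. (1) in $\mathcal S$ for which an exact power law has been proved.

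Let $\mu\ge0$ be an even Schwartz function that is constant on some interval $[-\delta,\delta]$, and let $n=\int\mu\,dv$. Put
$$
G(c)=\int\frac{\mu'(v)}{v-c}\,dv\quad({\rm Im}\,c\ge0),\qquad M_j=\int\frac{\mu'(v)}{v^{2j+1}}\,dv,
$$
with $G$ defined on the real axis by continuity. Near zero, $G(c)=\sum M_jc^{2j}$. We call $\mu$ *marginal* if $M_0=1$, $M_1>0$, and the dispersion relation $G(c)=k^2$ has no root with integer $k\ge1$ and ${\rm Im}\,c\ge0$ other than $k=1$, $c=0$. Such a plasma has no exponentially growing mode. Lemma 1 assigns to it real numbers $\kappa_1,\kappa_2,\dots$, computed by a finite recursion. The first is
$$
\kappa_1=\frac{M_1^2+3M_2}{24M_1}. \tag{2}
$$

**Theorem 1.** *Let $\mu$ be marginal, and suppose that $\kappa=\kappa_\ell$ is the first nonzero $\kappa_j$. If $\kappa>0$, there is a solution $f\not\equiv\mu$ that relaxes to $\mu$. Every such solution satisfies, for some $x_0$ and uniformly in $x$,*
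$$
E(x,t)=\Big(\frac{\ell+1}{\ell^2\kappa}\Big)^{\frac1{2\ell}}\,\frac{\sin(x-x_0)}{t^{1/\ell}}+O(t^{-2/\ell}). \tag{3}
$$
*If $\kappa<0$, only $f\equiv\mu$ relaxes to $\mu$.*

**Theorem 2.** *(a) Let $\mu$ be a two-stream profile: $\mu'=0$ on $[0,\delta]$, $\mu'>0$ on $(\delta,v_0)$, and $\mu'<0$ on $(v_0,\infty)$. If $G(0)=1$ and $G(\delta)<4$, then $\mu$ is marginal and $\kappa_1>0$. Equation (3) becomes*
$$
E=\sqrt{\frac{48M_1}{M_1^2+3M_2}}\;\frac{\sin(x-x_0)}{t}+O(t^{-2}).
$$

*(b) Let $\mu_0$ be a Maxwellian of density $n$, and let $1<p<\infty$ and $0\le s<1+1/p$. For every integer $\ell\ge1$ and every $E_0>0$ there are solutions in $\mathcal S$, with $\sup_{t\ge0}\|f(t)-\mu_0\|_{W^{s,p}}$ arbitrarily small, such that*
$$
E=E_0\,t^{-1/\ell}\sin x+O(t^{-2/\ell}).
$$

For $p=2$ the range of $s$ is sharp up to the endpoint. Indeed, Lin and Zeng [11, Sec. 5] proved that a solution which stays in a small $H^s$ neighborhood of a Maxwellian for all $t\ge0$, with $s>3/2$, has $(1+t)^{s-1}E\in L^2_{x,t}$. This excludes all the laws (3).

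The proof has three parts. We first build a four-dimensional family of states that is invariant to all orders. Next we estimate the deviation of a true solution from this family. That estimate is then used twice, to classify the relaxing solutions and to construct one.

Several ingredients come from earlier work. Formal finite-dimensional reductions of weakly resonant Vlasov bifurcations appear in Refs. [14,15]. The description of $f$ by its level curves is classical, cf. [16]. Construction backward from large times follows Merle [17]. From Ref. [11] we take the use of uniform smoothness to force decay, and the narrow modification of the Maxwellian.

Write $\langle\cdot\rangle$ for the mean over the periodic variable and $P=1-\langle\cdot\rangle$. Let $\Pi$ be the projection on the harmonics $\pm1$, and $\partial_x^{-1}$ the primitive with zero mean. Potentials have zero mean. The symbol $O(a^\infty)$ means $O(a^N)$ for every $N$.

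The family is parametrized by small $z=(A,B)\in\mathbb C^2$. It is described by a real function $\Sigma(z;x,\xi)$, with $\langle\Sigma\rangle=0$ and $\Sigma|_{z=0}=0$, such that $(1+\xi^2)^{1/2}\Sigma$ is bounded with all its derivatives. The relations
$$
v=\xi+\Sigma_x,\qquad \theta=x+\Sigma_\xi
$$
define a canonical map $\Psi_z:(\theta,\xi)\mapsto(x,v)$. Let $F=\mu\circ\Psi_z^{-1}$, where $\mu=\mu(\xi)$, and let $\Phi$ be the potential of $F$. Since $\int F\,dv=\int\mu\,(1+\Sigma_{x\xi})\,d\xi$, we have
$$
\Phi_{xx}=\int\mu'\Sigma_x\,d\xi . \tag{4}
$$
Given a function $g(z)$, let $D$ denote differentiation along $\dot A=B$, $\dot B=g$.

**Lemma 1.** *There are smooth $\Sigma$ and $g$ with the following properties. The estimates hold uniformly in $(x,\xi)$, with all derivatives in these variables.*

*(a) The residual $R=D\Sigma+\xi\Sigma_x+\frac12P(\Sigma_x^2)+\Phi$ is $O(|z|)$ everywhere and $O(|z|^\infty)$ for $|\xi|\ge\delta/4$.*

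*(b) The following identities are exact:*
$$
(A,\,B,\,g)=\frac1\pi\iint\big(1,\;-iv,\;i\Phi_x-v^2\big)\,Fe^{-ix}\,dx\,dv. \tag{5}
$$

*(c) For real $z$, $F(x,v)=F(-x,-v)$. For all $z$, $\Phi={\rm Re}(Ae^{ix})+O(|z|^2)$ and*
$$
\Sigma=-\frac{{\rm Im}(Ae^{ix})}{\xi}-\frac{{\rm Re}(Be^{ix})}{\xi^2}+O(|z|^2),\qquad|\xi|\ge\delta/4 .
$$

*(d) For every $J$,*
$$
g=\sum_{j=1}^J\kappa_j|A|^{2j}A+O\big(|A|^{2J+3}+|A||B|^2\big)+O(|z|^\infty).
$$
*Here $\kappa_1$ is given by Eq. (2). In general, $\kappa_j$ equals $c_jM_{2j}/M_1$ plus a real function of $M_1,\dots,M_{2j-1}$, with $c_j>0$.*

*Proof.* We first solve $R=0$ and Eq. (4) in formal power series in $z,\bar z$. With $\Sigma_x=\sum_{j\ge0}u_j(z;x)\,\xi^{-j-1}$, these equations read
$$
u_0=-\Phi,\qquad u_{j+1}=-\partial_x^{-1}Du_j-\tfrac12P\!\!\sum_{i+i'=j-1}\!\!u_iu_{i'},\qquad \Phi_{xx}+\Phi=\sum_{j\ge1}M_ju_{2j}. \tag{6}
$$
Set $\Phi={\rm Re}(Ae^{ix})+\chi$, where $\chi$ contains only harmonics $|k|\ge2$. Then $\Pi u_2={\rm Re}(ge^{ix})-\frac12\Pi(\Phi^2)$. The last equation in (6) becomes the fixed-point problem
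$$
\chi=(\partial_x^2+1)^{-1}(1-\Pi)\sum_{j\ge1}M_ju_{2j},\qquad
{\rm Re}(ge^{ix})=\tfrac12\Pi(\Phi^2)-\sum_{j\ge2}\frac{M_j}{M_1}\Pi u_{2j}. \tag{7}
$$

Give $A,\bar A$ weight 2 and $B,\bar B$ weight 3, and take $\chi,g$ of weight at least 4. Then $D$ raises weights by at least 1, and $u_j$ has weight at least $j+2$. Suppose that $\chi$ is changed in weights $\ge w$ and $g$ in weights $\ge w+1$. By induction, $u_j$ changes only in weights $\ge w+j-1$. The right sides of Eq. (7) therefore change only in weights $\ge w+1$ and $\ge w+2$, respectively. Iteration thus gives a unique formal solution. By Eq. (7), its $g$ has weight at least 6.

The iteration respects three symmetries: the rotation $(z,x)\to(e^{i\alpha}z,x-\alpha)$, the reflection $(z,x)\to(\bar z,-x)$, and the reversal $B\to-B$. The last two multiply $u_j$ by $(-1)^j$. Hence $g$ has real coefficients, is even in $B$, and satisfies $g(e^{i\alpha}z)=e^{i\alpha}g(z)$. This gives the form of the expansion in (d).

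The same count of weights shows that $M_i$, $i\ge2$, first affects $g$ in weight $2i+2$, and there only through the explicit term $-M_i\Pi u_{2i}/M_1$. At $z=(a,0)$ with $a$ real, the part of $u_{2i}$ of weight $2i+2$ is $-a^{i+1}\sigma_i$, where
$$
\sigma_0=\cos x,\qquad \sigma_{i+1}=\tfrac12P\sum_{i'+i''=i}\sigma_{i'}\sigma_{i''}.
$$
All Fourier coefficients of the $\sigma_i$ are nonnegative, because $P$ only deletes the constant term. Keeping just the product $\sigma_0\sigma_i$, we see by induction that $\sigma_{2j}$ contains $\cos x$ and $\sigma_{2j+1}$ contains $\cos2x$ with positive coefficients. Thus $c_j>0$. In particular, $\sigma_1=\frac14\cos2x$, $\Pi\sigma_2=\frac18\cos x$, and $\chi=\frac1{12}M_1a^2\cos2x+\dots$. Equation (7) gives $\kappa_1=M_1/24+M_2/(8M_1)$, which is Eq. (2).

Multiply the series for $\Sigma$ by an even cutoff in $\xi$ that vanishes near 0 and equals 1 for $|\xi|\ge\delta/4$. Borel's lemma, with radial cutoffs in $z$, gives smooth $\Sigma$ and $g$ with these Taylor series and symmetries. They satisfy (a), (c) and (d).

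The Vlasov residual $(D+v\partial_x-\Phi_x\partial_v)F$ equals $-R_\theta\mu'$ in the variables $(\theta,\xi)$, so it is $O(|z|^\infty)$ in $\mathcal S$. The first identity in (5) holds up to $O(|z|^\infty)$ by construction. Applying $D$ once and twice gives the other two to the same accuracy. Now take the first two integrals in (5) as new coordinates $z$, and the third as the new $g$. This preserves the symmetries and all Taylor series, and it makes (b) exact. ∎

We next compare a true solution with this family. Define
$$
A=\frac1\pi\iint fe^{-ix}\,dx\,dv,\qquad B=\dot A,\qquad h=f\circ\Psi_z-\mu,
$$
$$
\psi=\phi-\Phi,\qquad \beta=\ddot A-g(z),\qquad Y=\psi+{\rm Re}(\beta e^{ix}).
$$
By Eq. (5), $\psi$ contains only harmonics $|k|\ge2$. The single function $Y$ thus measures both the error in the potential and the error in the amplitude equation.

In the variables $(\theta,\xi)$ the particle Hamiltonian is
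$$
\tfrac12v^2+\phi+\dot z\cdot\nabla_z\Sigma=\tfrac12\xi^2+\tfrac12\langle\Sigma_x^2\rangle+R+\Xi,\qquad \Xi=\psi+\beta\cdot\nabla_B\Sigma .
$$
Here the dots between vectors denote real directional derivatives, and the mean is taken in $x$. With $\{p,q\}=p_\theta q_\xi-p_\xi q_\theta$, we obtain
$$
h_t+\omega h_\theta=Q:=\{\Xi+R,\ \mu+h\},\qquad \omega=\xi+\tfrac12\partial_\xi\langle\Sigma_x^2\rangle . \tag{8}
$$
From now on, means of $h$ and $Q$ are taken in $\theta$.

By Eq. (1), the triple $(A,\dot A,\ddot A)$ is given by the integrals (5) with $f,\phi$ in place of $F,\Phi$. Subtraction shows that $f-F$ is orthogonal to $e^{-ix}$ and to $ve^{-ix}$. We may therefore replace $v^2$ by $(v-i)^2$ in the third difference. This replacement will remove the double root of the dispersion relation. Together with Poisson's equation, it gives the Fourier coefficients of $Y$ for $k\ge1$:
$$
2\pi k^2Y_k=\iint b_k(v)\,(f-F)\,e^{-ikx}\,dx\,dv+\frac{\delta_{k1}}2\int\psi_x(\phi_x+\Phi_x)e^{-ix}dx . \tag{9}
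$$
Here $b_1=-(v-i)^2$, $b_k=1$ for $k\ge2$, and we set $b_{-k}=\bar b_k$. In particular, as long as $|z|+\|h\|_3$ is small,
$$
\|Y\|_{C^{j+2}}\le C_j\|h\|_j . \tag{10}
$$

**Lemma 2.** *There are constants $\eta,C,C_N>0$, depending only on the family of Lemma 1 (and $C_N$ on $N$), with the following property. Suppose that $|z|+\|h\|_3\le\eta$ for $t_0\le t\le T$, and that $h(T)=0$. The value $T=\infty$ is allowed if $\|h\|_3\to0$. Then, for every $N$,*
$$
\sup_{[t_0,T]}\|Y\|_{H^1}\le\sup_{[t_0,T]}\big(C_N|z|^N+C|z|\,\mathcal E\big),\qquad
\mathcal E=\|\langle h\rangle\|_0+\|h\|_{C^3(|\xi|\le\delta/4)} .
$$

*Proof.* Fix $t$ and a real function $y(x)$ with zero mean and $\|y\|_{H^1}=1$. Put
$$
\varphi^0(x,v)=\sum_{k\ne0}b_k(v)\,\bar y_k\,e^{-ikx},\qquad \varphi=\varphi^0\circ\Psi_{z(t)} .
$$
Since $\Psi_z$ preserves area, Eq. (9) gives
$$
\int Y_xy_x\,dx=\iint h\varphi\,d\theta\,d\xi+O(\eta\|Y\|_{H^1}). \tag{11}
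$$
Regard $\varphi^0$ as a function of $(\theta,\xi)$. For each $\xi$,
$$
\|\varphi\|_{H^1_\theta}\le C(1+\xi^2),\qquad\|\varphi-\varphi^0\|_{L^2_\theta}\le C|z|(1+\xi^2). \tag{12}
$$
As $\langle\varphi^0\rangle=0$, the mean $\langle h\rangle$ contributes at most $C|z|\mathcal E$ to Eq. (11).

For the rest of $h$, Eq. (8) gives
$$
Ph(\theta,\xi,t)=-\int_t^TPQ(\theta+\Omega,\xi,t')\,dt',\qquad\Omega(\xi)=\int_t^{t'}\omega\,dt''. \tag{13}
$$
With $\tau=t'-t$, the function $\Omega/\tau-\xi$ is $O(\eta)$ with all its derivatives. Introduce the weight $W=(1+\xi^2)^{3/2}$ and the norm
$$
[q]=\sum_{i=0}^2\|\partial_\xi^iq\|_{L^2_\xi H^{-i}_\theta}.
$$
Expand in harmonics $e^{ik\theta}$, $k\ne0$. For $\tau\ge1$, two integrations by parts in $\xi$ gain the factor $(k\tau)^{-2}$ and distribute at most two derivatives. The Cauchy–Schwarz inequality then gives, for all $\tau\ge0$,
$$
\Big|\iint PQ(\theta+\Omega,\xi)\,\varphi\,d\theta\,d\xi\Big|\le\frac{C\,[WQ]\,[\varphi/W]}{(1+\tau)^2}. \tag{14}
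$$

These norms cost no derivatives of $Y$ or $y$. To see this, let $\tilde q=q(x(\theta,\xi))$ and $\lambda=x_\xi/x_\theta$. For any $b(\theta,\xi)$,
$$
\partial_\xi(\tilde qb)=\partial_\theta(\tilde q\lambda b)+\tilde q\,\big(b_\xi-(\lambda b)_\theta\big).
$$
Using this identity twice, we find
$$
[\tilde qb]\le C\|q\|_{L^2}\sum_{|\alpha|\le2}\|\partial^\alpha b\|_{L^2_\xi L^\infty_\theta}.
$$
Both $\varphi$ and the brackets containing $\Xi$ are finite sums of such products. Hence $[\varphi/W]\le C$, and
$$
[W\{\Xi,\mu\}]\le C\|Y\|_{H^1},\qquad[W\{\Xi,h\}]\le C\eta\|Y\|_{H^1}.
$$
By Lemma 1(a), we also have $[W\{R,\mu+h\}]\le C_N|z|^N+C|z|\mathcal E$.

Only $\{\Xi,\mu\}=\Xi_\theta\mu'$ remains to be treated. On the support of $\mu'$ define
$$
\Xi^0=\sum_{k\ne0}d_kY_ke^{ik\theta},\qquad d_{\pm1}=-\xi^{-2},\qquad d_k=1\quad(|k|\ge2).
$$
Lemma 1(c) gives
$$
\|\Xi(\cdot+\Omega)-\Xi^0(\cdot+\xi\tau)\|_{L^2_\theta}\le C\eta(1+\tau)\|Y(t')\|_{H^1}.
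$$
In the integral $\iint\Xi_\theta(\theta+\Omega)\,\mu'\varphi$, replace $(\Xi,\Omega,\varphi)$ by $(\Xi^0,\xi\tau,\varphi^0)$. By Eq. (12) and one integration by parts in $\theta$, the error is at most $C\eta(1+\tau)\|Y(t')\|_{H^1}$. By Eq. (14), applied to both integrals, it is also at most $C(1+\tau)^{-2}\|Y(t')\|_{H^1}$. The smaller of the two factors has integral $O(\eta^{1/3})$ over $\tau>0$.

Collecting the terms and taking the supremum over $y$, we arrive at
$$
Y_k(t)+\int_t^TK_k(t'-t)\,Y_k(t')\,dt'=Z_k(t),\qquad K_k(\tau)=\frac ik\int b_kd_k\,\mu'e^{ik\xi\tau}d\xi, \tag{15}
$$
where
$$
\|Z(t)\|_{H^1}\le\sup_{[t,T]}\big(C\eta^{1/3}\|Y\|_{H^1}+C_N|z|^N+C|z|\mathcal E\big).
$$

Let $k\ge1$, ${\rm Im}\,c\le0$, and $G_-(c)=\overline{G(\bar c)}$. The symbol $1+\int_0^\infty K_ke^{-ikc\tau}d\tau$ equals
$$
1-\frac{G_-(c)}{k^2}\quad(k\ge2),\qquad\qquad\frac{(c-i)^2}{c^2}\big(1-G_-(c)\big)\quad(k=1).
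$$
The second formula follows from the partial fractions of $(\xi-i)^2/[\xi^2(\xi-c)]$, using $\int\mu'/\xi=1$ and $\int\mu'/\xi^2=0$. Its value at $c=0$ is $M_1$. Since $\mu$ is marginal, none of the symbols vanishes.

The Paley–Wiener theorem [18] states that an $L^1(0,\infty)$ kernel whose symbol has no zero in the closed half-plane has an $L^1$ resolvent kernel. Here $\|K_k\|_{L^1}=O(k^{-2})$, so the norms of the resolvent kernels are summable in $k$. Equation (15) therefore implies $\sup\|Y\|_{H^1}\le C\sup\|Z\|_{H^1}$. The left side is finite by Eq. (10), and for small $\eta$ the term with $\eta^{1/3}$ can be absorbed. ∎

We now prove the classification in Theorem 1. Let $f$ relax to $\mu$, so that $z\to0$ and $h\to0$ in $\mathcal S$. For large $t$, let $z_*,A_*,B_*,h_*$ be the suprema over $[t,\infty)$ of $|z|,|A|,|B|,\|h\|_3$. We claim that
$$
h_*=O(z_*^\infty). \tag{16}
$$

Fix $N$ and put $\varepsilon=z_*^{N+1}+z_*h_*$. By Lemma 2, $\|Q\|_{L^2}\le C\varepsilon(t)$ on $[t,\infty)$. By Eq. (8), $Ph(t)$ then differs from $Ph(\theta+\Omega,\xi,t+\tau)$ by $O(\tau\varepsilon)$ in $L^2$. All norms of $h(t+\tau)$ are bounded, so $j$ integrations by parts in $\xi$ give
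$$
\|Ph(t)\|_{H^{-j}}\le C_j(\tau^{-j}+\tau\varepsilon).
$$
Optimize in $\tau$, take $j$ large, and interpolate with the bounds on high derivatives. The result is $\|Ph(t)\|_{L^\infty}\le C_\nu\varepsilon^{1-\nu}$ for every $\nu>0$.

The mean $\langle h\rangle$ does not phase mix. We control it by the intersection property familiar from the theory of twist maps. The curve $\Psi_{z(t)}(\{\xi=\xi_0\})$ winds once around the cylinder and has $\oint v\,dx=2\pi\xi_0$. The particle flow conserves this integral, because $\langle E\rangle=0$. At any later time $t'$ the transported curve must therefore meet the circle $v=\xi_0$, since otherwise the area between them would be nonzero. As $f$ is constant along orbits,
$$
\min_\theta|h(\theta,\xi_0,t)|\le\|f(t')-\mu\|_{L^\infty}\to0 .
$$
Thus $h(\cdot,\xi_0,t)$ has a zero for every $\xi_0$, and $|\langle h\rangle|\le\|Ph\|_{L^\infty}$.

One more interpolation with the bounds in $\mathcal S$ yields
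$$
h_*\le C\,(z_*^{N+1}+z_*h_*)^{N/(N+1)} .
$$
If $h_*\ge z_*^N$, the bracket is at most $2z_*h_*$, and so $h_*\le Cz_*^N$. This proves Eq. (16). If $z_*$ ever vanishes, then $f=\mu$ at that time and hence always. Assume from now on that $z_*>0$. Equations (10) and (16) and Lemma 1(d) give
$$
\ddot A=\kappa|A|^{2\ell}A+O\big(|A|^{2\ell+3}+|A||B|^2\big)+O(z_*^\infty). \tag{17}
$$

Let $\kappa>0$. The elementary inequality $B_*^2\le4A_*\sup_{[t,\infty)}|\ddot A|$ and Eq. (17) imply $B_*^2\le CA_*^{2\ell+2}+CA_*B_*^2$. Hence $B_*\le CA_*^{\ell+1}$ and $z_*\le2A_*$ for large $t$. Moreover,
$$
\frac12\frac{d^2}{dt^2}|A|^2\ge\frac\kappa2|A|^{2\ell+2}-O(A_*^\infty). \tag{18}
$$
If $|A|$ attained its supremum over $[t,\infty)$ at an interior point, the right side of Eq. (18) would be positive there, which is impossible. Therefore $r=|A|=A_*$ is positive and nonincreasing, and
$$
|B|\le Cr^{\ell+1},\qquad\ddot A=\kappa r^{2\ell}A+O(r^{2\ell+3}),\qquad\int_t^\infty r^{2\ell+2}dt'\le Cr^{\ell+2}.
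$$
The last bound comes from integrating Eq. (18).

Put $\gamma=\sqrt{\kappa/(\ell+1)}$. The quantities $|B|^2-\gamma^2r^{2\ell+2}$ and ${\rm Im}(\bar AB)$ tend to zero, and their derivatives are $O(r^{3\ell+4})$ and $O(r^{2\ell+4})$. They are therefore $O(r^{2\ell+4})$ and $O(r^{\ell+4})$, respectively. For $A=re^{i\alpha}$ this means
$$
\dot r=-\gamma r^{\ell+1}\big(1+O(r^2)\big),\qquad\dot\alpha=O(r^{\ell+2}).
$$
Integration gives $r=(\ell\gamma t)^{-1/\ell}+O(t^{-2/\ell})$ and $\alpha=-x_0+O(t^{-2/\ell})$. Since $E=r\sin(x+\alpha)+O(r^2)$, Eq. (3) follows.

For $\kappa<0$ we use the conserved energy $\frac12\iint v^2f+\frac12\int E^2$. Its value on $F$ minus its value on $\mu$ is
$$
e(z)=-\frac16\iint\mu'\big[(\xi+\Sigma_x)^3-\xi^3\big]dx\,d\xi+\frac12\int\Phi_x^2\,dx .
$$
By Lemma 1(c), the quadratic part of $e$ is $-\frac\pi2M_1|B|^2$. By the symmetries, its Taylor series has the form $e_0(|A|)-\frac\pi2M_1|B|^2+O(|z|^2|B|^2)$. Since $F$ solves Eq. (1) to all orders, $De=O(|z|^\infty)$. For real $z$, the terms of this identity that are linear in $B$ give $e_0'(a)=\pi M_1\kappa a^{2\ell+1}+\dots$. Hence
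$$
e=-\frac\pi2M_1\Big(|B|^2+\frac{|\kappa|}{\ell+1}|A|^{2\ell+2}\Big)\big(1+o(1)\big).
$$
But $f$ has the same energy as $\mu$, so $|e(z(t))|\le C\|h\|_0=O(z_*^\infty)$. Thus $z_*^{2\ell+2}=O(z_*^\infty)$, which contradicts $0<z_*\to0$.

It remains to construct a relaxing solution for $\kappa>0$. Fix a small $a_0$ and take $0<a_1<a_0$. Solve Eq. (1) backward from a time $T$, with $f(T)=F$ at $z=(a_1,-\gamma a_1^{\ell+1})$. By Eq. (5), $z(T)$ has this value and $h(T)=0$. The symmetry in Lemma 1(c) persists, so $A=a(t)$ is real. Put $q=-\dot a/a^{\ell+1}$, and consider the largest interval $[t_0,T]$ on which
$$
0<a\le a_0,\qquad\gamma/2\le q\le2\gamma,\qquad\|h\|_3\le a^{2\ell},\qquad h=0\ \text{ for }|\xi|\le\delta/2. \tag{19}
$$
All constants below are independent of $a_0$ and $a_1$. Since $d(a^{-\ell})/dt=\ell q$, the interval is finite, $a$ decreases with time, and $\int_t^Ta^Ndt'\le C_Na(t)^{N-\ell}$ for $N>\ell$.

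Averaging Eq. (8) gives $\partial_t\langle h\rangle=\langle\{\Xi+R,h\}\rangle$. Therefore
$$
\mathcal E(t)\le\int_t^T\big(C\|Y\|_{H^1}+C_Na^N\big)a^{2\ell}dt'\le C\sup_{[t,T]}\|Y\|_{H^1}+C_Na(t)^N .
$$
Insert this into Lemma 2 on $[t,T]$. The small factor $|z|\le2a_0$ lets us absorb the term with $Y$, so $\|Y\|_{H^1}=O(a^\infty)$. By Eq. (10), $Y$ is bounded in $C^5$. Interpolation gives $\|Y\|_{C^4}=O(a^\infty)$.

Suppose that $\|Y\|_{C^{j+1}}=O(a^\infty)$ for some $j\ge3$. Then $\Xi+R$ is $O(a^\infty)$ in $C^{j+1}$ on $|\xi|\ge\delta/4$. Follow an orbit
$$
\dot\theta=\omega+(\Xi+R)_\xi,\qquad\dot\xi=-(\Xi+R)_\theta \tag{20}
$$
forward from time $t$, starting at $|\xi|\ge\delta/2$. For small $a_0$, its $\xi$ changes by less than $\delta/4$ up to time $T$.

For a solution $(\Delta\theta,\Delta\xi)$ of the linearization of Eq. (20), the quantity $a^{2\ell}|\Delta\theta|+|\Delta\xi|$ has growth rate at most $Ca^{2\ell}$, which is integrable. First derivatives of the orbit at time $t'$ with respect to its starting point are thus $O(a(t')^{-2\ell})$. Derivatives of order up to $j$ solve the same linear system, with sources that are polynomials with bounded coefficients in lower derivatives. By induction they are bounded by a fixed power of $1/a(t')$. Consequently
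$$
\xi(T)-\xi=-\int_t^T(\Xi+R)_\theta\,dt'=O\big(a(t)^\infty\big)\quad\text{in }C^j .
$$
Since $h(t)=\mu(\xi(T))-\mu(\xi)$, we obtain $\|h\|_j=O(a^\infty)$, and also $h=0$ for $|\xi|\le3\delta/4$. Equation (10) now gives $\|Y\|_{C^{j+2}}=O(a^\infty)$, so the argument applies to every $j$.

For small $a_0$, these conclusions strictly improve the last two conditions in (19). Both then persist slightly before $t_0$, the last one because orbits move at a finite speed in $\xi$. Finally, $\ddot a=g+\beta$ gives
$$
\dot q=a^\ell\big[(\ell+1)q^2-\kappa+O(a^2)\big].
$$
This is positive at $q=2\gamma$ and negative at $q=\gamma/2$. Going backward from $q=\gamma$, neither value can be reached. The interval therefore ends only when $a(t_0)=a_0$.

Shift time so that $t_0=0$, and let $a_1\to0$. Then $T\to\infty$, and $\|f(t)-\mu\|_j\le C_j(1+t)^{-1/\ell}$ on $[0,T]$, uniformly in $a_1$. Equation (1) bounds the time derivatives as well. By the Arzelà–Ascoli theorem, a subsequence converges in $\mathcal S$, locally uniformly in time, to a nonnegative solution with the same bounds. It relaxes to $\mu$ and has $A(0)=a_0\ne0$. Theorem 1 is proved. ∎

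We turn to the equilibria of Theorem 2. For a two-stream profile,
$$
(v_0^2-c^2)\big(G(c)-k^2\big)=\int_0^\infty\frac{2v\,(v_0^2-v^2)\,\mu'}{v^2-c^2}\,dv+k^2c^2+{\rm const},
$$
with a real constant and a nonnegative numerator. The imaginary part of the right side has the sign of ${\rm Im}\,c^2$, so there is no root with $c^2$ nonreal. For real $c^2\le\delta^2$ the right side increases strictly with $c^2$. If $k=1$, it vanishes only at $c=0$. If $k\ge2$, it is negative throughout, because $G(\delta)<4$.

For real $|c|>\delta$, ${\rm Im}\,G=\pi\mu'(c)$ vanishes only at $c=\pm v_0$. There
$$
G=\int_0^\infty\frac{2v\mu'}{v^2-v_0^2}\,dv<0 ,
$$
so these points are not roots either. Finally,
$$
M_{j+1}-\frac{M_j}{v_0^2}=\int\frac{\mu'}{v^{2j+1}}\Big(\frac1{v^2}-\frac1{v_0^2}\Big)dv>0 .
$$
Hence $M_1,M_2>0$, and part (a) follows from Eq. (2).

For part (b) we first cut a narrow valley into the Maxwellian. Let $I=-\int\mu_0'/v\,dv>0$. Take a smooth function $w_0$ that is positive on $(0,1)$ and zero elsewhere. Let $w$ be odd, with $w(v)=w_0\big((v-d)/(1-d)\big)$ for $v>0$. As $d\downarrow0$, both
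$$
I_0=\int\frac{w}{v}\,dv\qquad\text{and}\qquad I_1=\int\frac{w}{v-d}\,dv
$$
tend to $2\int w_0/v\,dv$, by dominated convergence. Fix $d$ so that $(1+I)(I_1/I_0-1)<2$.

Let $\vartheta$ be smooth and even, zero on $[0,1]$, positive on $(1,\infty)$, and equal to 1 on $[2,\infty)$. Define $\mu$ by
$$
\mu'=\Lambda\big[\vartheta(v/\epsilon)\,\mu_0'(v)+\lambda\,w(v/\epsilon)\big],\qquad\mu(\infty)=0,
$$
where $\Lambda$ makes the density equal to $n$. Let $\lambda$ range over a compact subset of $(0,\infty)$. Then $\mu/\Lambda-\mu_0=\epsilon\,U(v/\epsilon)$, where $U$ is supported in $[-2,2]$ and is bounded with all derivatives. Hence $\Lambda=1+O(\epsilon^2)$, $\mu>0$ for small $\epsilon$, and
$$
\|\mu-\mu_0\|_{W^{s,p}}=O(\epsilon^{1+1/p-s}).
$$
This is a two-stream profile with $\delta=d\epsilon$ and $v_0=\epsilon$. It satisfies
$$
G(0)=-I+\lambda I_0+O(\epsilon),\qquad G(\delta)-G(0)\le\Lambda\lambda(I_1-I_0),
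$$
where the inequality holds because the Maxwellian part contributes negatively. By continuity, some $\lambda=(1+I)/I_0+O(\epsilon)$ gives $G(0)=1$. Then $G(\delta)<4$ for small $\epsilon$, and $\mu$ is marginal by part (a).

With this $\mu$ fixed, we adjust the higher moments on a still smaller scale $\epsilon'$. For $2\le j\le2\ell$ choose odd smooth functions $w_j$, supported in $1<|v|<2$, such that
$$
\int w_j\,v^{-2i-1}dv=\delta_{ij},\qquad-1\le i\le2\ell .
$$
Given real numbers $\lambda_j$, add $\sum_j\lambda_j\epsilon'^{\,2j}w_j(v/\epsilon')$ to $\mu'$. The density, $M_0$ and $M_1$ are unchanged, and each $M_j$ with $2\le j\le2\ell$ increases by exactly $\lambda_j$. The change of $\mu$ is supported in $|v|\le2\epsilon'$ and is $O(\epsilon')$ in $C^4$.

The change of $G$ is at most $C\epsilon'^{\,2}\min(1,|c|^2)$. On the other hand, marginality gives $|G(c)-k^2|\ge C^{-1}\min(1,|c|^2)$ for all $k\ge1$ and ${\rm Im}\,c\ge0$. For small $\epsilon'$ the new profile is therefore positive and marginal, with $\delta=\epsilon'$.

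By Lemma 1(d), we can choose $M_2,M_4,\dots,M_{2\ell}$ in turn so that $\kappa_1=\dots=\kappa_{\ell-1}=0$ and $\kappa_\ell=(\ell+1)/(\ell^2E_0^{2\ell})$. Take the solution of Theorem 1, translate it in $x$, and start it at a sufficiently late time. This proves Theorem 2. ∎

The results bear on the question of ergodicity raised in Ref. [2]. For every solution in Theorem 1, Eqs. (10), (16) and (20) show that $\dot\xi=O(t^{-N})$ for all $N$, uniformly outside the strip $|\xi|\le\delta/4$. The distance of $\xi$ from this strip thus has uniformly bounded total variation at large times. Since $v-\xi=O(t^{-1/\ell})$, one constant bounds $|v(t)-v(0)|$ for all particles and all $t\ge0$. The bound on particle acceleration asserted in Ref. [2] therefore holds for these solutions, even when $\ell\ge2$ and the field is not square integrable in time. Their final state has $M_0>0$, so it is not a decreasing function of energy, as a Lynden-Bell state [19] would be.

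The mechanism differs from the one proposed in Ref. [2]. At large times, any trapping takes place where $f$ is constant, and the power law comes from the nonlinear response of the passing particles. The universality proved here concerns solutions that converge in $\mathcal S$ to a marginal equilibrium. We make no claim about generic initial data, about solutions that converge only weakly, or about the $t^{-5/2}$ law proposed in Ref. [2] for the Euler equation.

---

[1] R. McGehee, J. Differential Equations **14**, 70 (1973).

[2] M. B. Isichenko, Phys. Rev. Lett. **78**, 2369 (1997); arXiv:chao-dyn/9612021.

[3] L. D. Landau, J. Phys. USSR **10**, 25 (1946).

[4] G. Manfredi, Phys. Rev. Lett. **79**, 2815 (1997).

[5] E. Caglioti and C. Maffei, J. Stat. Phys. **92**, 301 (1998).

[6] C. Mouhot and C. Villani, Acta Math. **207**, 29 (2011).

[7] J. Bedrossian, N. Masmoudi, and C. Mouhot, Ann. PDE **2**, 4 (2016).

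[8] A. D. Ionescu, B. Pausader, X. Wang, and K. Widmayer, arXiv:2405.04473.

[9] J. Bedrossian, Tunisian J. Math. **3**, 121 (2021).

[10] Y. Luo, arXiv:2611.25540.

[11] Z. Lin and C. Zeng, Commun. Math. Phys. **306**, 291 (2011); arXiv:1003.3005.

[12] E. Faou and F. Rousset, Arch. Ration. Mech. Anal. **219**, 887 (2016).

[13] J. Barré, A. Olivetti, and Y. Y. Yamaguchi, arXiv:1104.1890.

[14] N. J. Balmforth, P. J. Morrison, and J.-L. Thiffeault, arXiv:1303.0065.

[15] J. Barré, D. Métivier, and Y. Y. Yamaguchi, arXiv:1909.11344.

[16] V. E. Zakharov, Funct. Anal. Appl. **14**, 89 (1980).

[17] F. Merle, Commun. Math. Phys. **129**, 223 (1990).

[18] G. Gripenberg, S.-O. Londen, and O. Staffans, *Volterra Integral and Functional Equations* (Cambridge University Press, 1990), Chap. 2, Theorem 4.1.

[19] D. Lynden-Bell, Mon. Not. R. Astron. Soc. **136**, 101 (1967).
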